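\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\ek}{\mathsf{ek}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bC}{\mathbf C}
\newcommand{\bA}{\mathbf A}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\poly}{\mathsf{poly}}

\title{Hardness of Planted Clique and of Certifying Independence Number\\ from Circular-Secure Module-LWE}
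\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the hardness of certifying upper bounds on the independence number of a random $\ell$-uniform hypergraph, and of detecting an independent set planted in it. For $\ell=2$ and density $1/2$, the second task is the planted clique problem. The usual evidence for hardness consists of lower bounds against restricted algorithms, such as low-degree polynomials and Sum-of-Squares. We give a reduction from a lattice assumption, which applies to all efficient algorithms.

The assumption is the circular security of Module-LWE, as used in fully homomorphic encryption, at a security level close to the cost of the best known attacks. Under it, for every fixed $\ell\ge2$, no polynomial-time algorithm detects a planted independent set of size
\[
k=\exp\big((\log\log n)^{2-o(1)}\big),
\]
and every polylogarithmic size requires time $n^{(\log n)^{\Omega(1)}}$. In particular, no efficient algorithm certifies any polylogarithmic bound on the independence number. The reduction produces the standard planted distribution. Under a second, less studied assumption, which adds a key cycle with sparse LWE, we reach $k=2^{(\log n)^{\Omega(1)}}$. We do not reach polynomial sizes.

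The main tool is a way to decrypt many ciphertexts with many keys and one common hint, where each key and the hint are much shorter than the security parameter. It is based on multivariate division by cyclotomic polynomials.
\end{abstract}

\section{Introduction}

A set of vertices of a hypergraph $H$ is independent if it includes no hyperedge, and $\alpha(H)$ denotes the size of a largest such set. Already for graphs, approximating $\alpha$ within $n^{1-\varepsilon}$ is NP-hard \cite{Has99,Zuc07}. Random instances appear to be hard as well. A random $\ell$-uniform hypergraph of density $p$ has $\alpha(H)=O((\log n/p)^{1/(\ell-1)})$ with high probability \cite{KS98}, and the known efficient certificates give far larger bounds. Kothari, Louis, Paul and Raghavendra \cite{KLPR26} certify $O(\sqrt n/p^{1/\ell})$ over a wide range of densities. They conjecture that this is the computational threshold, and they support the conjecture with a planted distribution that fools low-degree polynomials.

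Such lower bounds stand in for a statement about all efficient algorithms. At present that statement is simply assumed, most often as the planted clique conjecture. One would like to derive it from the hardness of a problem that has nothing to do with planted subgraphs. For hypergraphs, Luo and Zhang \cite{LZ20} ask explicitly for further evidence of hardness.

We derive a subpolynomial version of the conjecture from a lattice assumption. The result has three features.
\begin{enumerate}
\item \textbf{All algorithms.} It rules out arbitrary circuits of polynomial, and even superpolynomial, size.
\item \textbf{The standard distribution.} The hard instances are random hypergraphs with a uniformly random planted independent set, for every arity $\ell\ge2$.
\item \textbf{A superpolylogarithmic gap.} At constant density, the planted set is larger than any fixed power of the typical independence number.
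\end{enumerate}

\subsection{Our Models and Results}

Throughout, $\ell\ge2$ is fixed, $t=\ell-1$, and logarithms are in base two.

\begin{definition}[Null and Planted Models]
In $\cH_0(n,\ell,p)$, every $\ell$-subset of $[n]$ is a hyperedge independently with probability $p$. To sample $\cH_{\rm pl}(n,\ell,p,k)$, draw $H\sim\cH_0(n,\ell,p)$ and delete all hyperedges inside a uniformly random $k$-set.
\end{definition}

\begin{definition}[Certificate]
A certificate is an algorithm that outputs a number at least $\alpha(H)$ on every input $H$.
\end{definition}

Let $m$ be a product of distinct odd primes, and let $R=\Z[\zeta_m]$ be the cyclotomic ring of degree $d=\varphi(m)$. For a prime $Q$, put $R_Q=R/QR$. The norm $\|\cdot\|$ is the largest absolute coordinate in the basis of Section~\ref{sec:rings}.

\begin{definition}[Module-LWE with an Evaluation Key]
Let $s\in R_Q^r$ be a secret. Its dimension is $\lambda=rd$. A \emph{sample} is a pair $(a,\ip{a,s}+\eta)$, where $a\in R_Q^r$ is uniform and $\eta\in R$ is an independent error. Let $\bG=I_{r+1}\otimes(1,2,\dots,2^{\lceil\log Q\rceil-1})$. A \emph{GSW encryption} \cite{GSW13} of a bit $\beta$ is $\beta\bG$ plus a matrix whose columns are fresh samples. The \emph{evaluation key} $\ek$ consists of GSW encryptions of the bits of $s$.
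\end{definition}

\begin{assumption}[Circular Module-LWE]\label{ass:A}
There is a constant $C\ge2$ such that the following holds whenever $\lambda$ is sufficiently large, $r\ge m$, and $\log^3\lambda\le\log Q\le\lambda^{1/(2C)}$. Put $T=2^{\lambda/\log^C Q}$. For some distribution of secrets and some distribution of errors with $\|\eta\|\le\lambda^C$, no circuit of size $T$ that is given $\ek$ distinguishes fresh samples from uniform pairs with advantage more than $1/T$.
\end{assumption}

\begin{remark}
The intended errors are truncated Gaussians. Without $\ek$, this is Module-LWE, which has reductions from worst-case lattice problems \cite{LS15}. The best known attacks take time $2^{\widetilde\Omega(\lambda/\log Q)}$. That $\ek$ does not help an attacker is the circular security assumption behind bootstrapped homomorphic encryption \cite{Gen09,MV24}. It is not known to follow from a worst-case assumption.
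\end{remark}

Our main theorem trades the size of the planted set against the running time.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:A}, there is $c=c(\ell)>0$ such that the following holds for all large $n$. Let $p\le1/2$, let $D$ be an integer with $2\le D\le c\log\log n/(\log\log\log n)^2$, and let
\[
k\le(\log n)^{cD/\log D}.
\]
Then no circuit of size $n^{(\log n)^{c/\log D}}$ distinguishes $\cH_{\rm pl}(n,\ell,p,k)$ from $\cH_0(n,\ell,p)$ with advantage more than $n^{-1/3}$.
\end{theorem}

\begin{corollary}\label{cor:main}
Under Assumption~\ref{ass:A}, the following hold for every $p\le1/2$.
\begin{enumerate}
\item For every constant $a$, detecting a planted independent set of size $(\log n)^a$ with constant advantage requires circuits of size $n^{(\log n)^{\Omega(1)}}$.
\item For some $k=\exp\big(\Omega((\log\log n)^2/(\log\log\log n)^3)\big)$, every polynomial-time certificate outputs at least $k$ on $\cH_0(n,\ell,p)$ with probability $1-o(1)$.
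\end{enumerate}
\end{corollary}

At $p=1/2$, exhaustive search detects a planted set that is well above the typical independence number in time $n^{O(\log n)}$. So the first item determines the complexity up to the power of $\log n$ in the exponent. The second item applies also to the semirandom model of \cite{KLPR26}, whose adversary may choose to add no hyperedges.

We obtain much larger sets if security survives a key cycle between GSW and an encryption scheme based on sparse LWE. This is Assumption~\ref{ass:B}, stated in Section~\ref{sec:cycle}.

\begin{theorem}\label{thm:cycle}
Under Assumption~\ref{ass:B}, there is $c'=c'(\ell)>0$ such that the following holds for all large $n$, all $p\le1/2$ and all $k\le2^{(\log n)^{c'}}$. No circuit of size $n^{(\log n)^{c'}}$ distinguishes $\cH_{\rm pl}(n,\ell,p,k)$ from $\cH_0(n,\ell,p)$ with advantage more than $n^{-1/3}$.
\end{theorem}

\begin{center}
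\small
\begin{tabular}{llll}
\toprule
&\textbf{Algorithms ruled out}&\textbf{Size at $p=1/2$}&\textbf{Assumption}\\
\midrule
\cite{BHK+16} ($\ell=2$)&Sum-of-Squares&$n^{1/2-o(1)}$&none\\
\cite{KLPR26}&low-degree polynomials&$n^{1/2-o(1)}$&none\\
Theorem~\ref{thm:main}&all efficient algorithms&$\exp((\log\log n)^{2-o(1)})$&\ref{ass:A}\\
Theorem~\ref{thm:cycle}&all efficient algorithms&$2^{(\log n)^{\Omega(1)}}$&\ref{ass:B}\\
\bottomrule
\end{tabular}
\end{center}

\begin{remark}
Both theorems stop at $k=n^{o(1)}$, so they fall short of the threshold $\sqrt n/p^{1/\ell}$. They have content only when $k$ exceeds the typical independence number. This includes all $p\ge1/\poly(\log n)$, but not polynomially small $p$.
\end{remark}

\subsection{Motivation and Related Works}

\paragraph{Planted Clique.}
Cliques of size $\Omega(\sqrt n)$ can be found in polynomial time \cite{AKS98}. Below that size there are lower bounds for Markov chains \cite{Jer92}, statistical queries \cite{FGR+13} and Sum-of-Squares \cite{BHK+16}. Juels and Peinado \cite{JP00} relate planted cliques of size below $2\log n$ to finding cliques in an unplanted graph. Counting cliques has a worst-case to average-case reduction \cite{BBB19}, but that reduction does not address detection. Hirahara and Shimizu \cite{HS24} show that many forms of the conjecture are equivalent. The conjecture is also a starting point for reductions in statistics \cite{BB20}, game theory \cite{HK11} and cryptography \cite{GHJS25}.

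\paragraph{Statistical Hardness from Lattices.}
Lattice assumptions give hardness for learning Gaussian mixtures \cite{BRST21,GVV22}, and for sparse noisy equations and tensor completion \cite{BBTV24}. We know of no published reduction from a lattice or coding assumption to planted clique.

\paragraph{Homomorphic Encryption.}
We use Gentry's bootstrapping \cite{Gen09}, the GSW scheme \cite{GSW13}, and the sanitization method of Ducas and Stehl\'e \cite{DS16}. Barak, Haitner, Hofheinz and Ishai \cite{BHHI10} observed that such tools allow one to encrypt arbitrary functions of the key. Lemma~\ref{lem:enc} records this known fact with the parameters that we need. Short decryption hints appear in work on obfuscation \cite{BDGM20,GP21}, where they are longer than the security parameter. Our hints have to be short enough to guess.

\section{Technical Overview}

We describe the graph case, with $p=1/2$. The reduction receives $\ek$ and a list of pairs, which are either samples or uniform. With them it can encrypt any efficiently computable function of $s$, although it cannot decrypt.

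\paragraph{Vertices as guesses.}
Split the vertices into $k$ blocks, and associate with block $j$ a short key $\kappa_j(s)$. As in the reduction of \cite{FGL+96}, each vertex of the block is labeled with a guess for that key. The planted vertex $v_j^*$ will carry the correct guess. There must be a vertex for every guess, so a key can have only $O(\log n)$ bits.

To connect a new vertex to the earlier ones, draw a random bit $\tau(v)$ for every earlier vertex $v$, and encrypt the message $(\tau(v_j^*))_j$. Suppose that the $j$th bit can be decrypted from $\kappa_j$ and a common hint of $O(\log n)$ bits. Guess the hint, let every $v$ decrypt with its own label, and make the edge indicator the sum modulo two of $\tau(v)$ and the result. For $v\ne v_j^*$, the bit $\tau(v)$ is independent of the ciphertexts, so the edge is random. For $v_j^*$ the two bits cancel if the hint was right. Polynomially many attempts therefore produce the next planted vertex. If the input pairs are uniform, then all ciphertexts are independent of $\tau$, and the graph is exactly random.

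\paragraph{Short keys and short hints.}
The difficulty is that the encryption must have $\omega(\log n)$ bits of security. Regard ring elements as polynomials, and let a key be the value of $s$ at a point. This is shorter than $s$ by a factor of the ring degree $d$. The key determines the value of $b-\ip{a,s}$ at that point, where the product is taken \emph{without} reduction modulo the cyclotomic polynomial $\Phi_m$. The unreduced product is off by a multiple of $\Phi_m$, which we treat as a carry. We interpolate the message by a polynomial, write it in base $\Phi_m$, and encrypt its digits from the lowest upward, absorbing each carry into the next digit. The top digits are left over, and they form the hint.

In one variable this fails. The errors are multiplied by values of polynomials of degree $k$, which forces $\log Q\ge k$ and makes the keys too long. So we place the $k=\Delta^D$ keys on a grid in $D$ dimensions, and present $R$ as a tensor product of $D$ smaller cyclotomic rings. The errors now grow only by $\Delta^{O(D\Delta)}$. The carries accumulate on the $D$ far faces of a box. On each face we recurse with one variable fewer, using a coarser tensor decomposition of the \emph{same} ring. The step with $i$ variables multiplies the length of the hint by about $m^{1/i}$. The final hint has length $m^{O(\log D)}$, while $k=m^{\Omega(D)}$. This is the source of the exponent $D/\log D$ in Theorem~\ref{thm:main}.

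\paragraph{Removing wrong guesses.}
A wrong hint may still decrypt many bits correctly, which would leave visible structure around the planted set. We therefore encrypt one more bit, which says whether the hint was right, and we guess the unreduced decryption polynomial of this last ciphertext. Each earlier vertex tests the guess at one point, and receives a random edge if the test fails. Two distinct low-degree polynomials agree at few points, so a failed attempt is random on all but a few planted vertices. The remaining bias disappears when the failed attempts are mixed with many ordinary vertices.

\section{Technical Preliminaries}

We always assume that $\lambda$ is large and that the parameters are in the range of Assumption~\ref{ass:A}. Absolute values and norms modulo $Q$ refer to representatives in $(-Q/2,Q/2)$. For an integer polynomial, $\|\cdot\|_1$ is the sum of the absolute values of its coefficients.

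\subsection{Cyclotomic Rings}\label{sec:rings}

If $m=\prod_{x\in L}m_x$ is a factorization into coprime integers, then $X_x\mapsto\zeta_{m_x}$ gives an isomorphism
\begin{equation}\label{eq:tensor}
\Z[X_x:x\in L]\big/\big(\Phi_{m_x}(X_x):x\in L\big)\cong R.
\end{equation}
Indeed, the map is onto and both sides are free of rank $d$. For the factorization into primes, the reduced monomials give the ``powerful basis'' of \cite{LPR13}, which we use for coordinates. It consists of $m$th roots of unity, and every $m$th root of unity has coordinates in $\{0,\pm1\}$. Hence $\|uv\|\le d^2\|u\|\|v\|$.

Given a factorization indexed by $L$, let $\pi_L:\Z_Q[X_x:x\in L]\to R_Q$ be the quotient map. Each basis element is uniquely $\prod_x\zeta_{m_x}^{i_x}$ with $0\le i_x<m_x$. Let $\iota_L$ be the linear map that sends it to the monomial $\prod_xX_x^{i_x}$. Then $\pi_L\iota_L$ is the identity, and $\|\iota_L\eta\|_1\le d\|\eta\|$. The \emph{decryption polynomial} of a pair $(a,b)$ is
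\[
\Dec_L(a,b)=\iota_Lb-\ip{\iota_La,\iota_Ls}.
\]
It has degree less than $2m_x$ in $X_x$, and its image under $\pi_L$ is $b-\ip{a,s}$. Its value at a point $y$ is determined by $(a,b)$ and the vector $(\iota_Ls)(y)\in\Z_Q^r$. For the factorization with the single factor $m$, we omit the subscript $L$.

\subsection{Encrypting Hidden Values}

A \emph{hidden value} is a value $f(s)$ for which the reduction holds a Boolean circuit $f$.

\begin{lemma}\label{lem:enc}
There are a bound $B=2^{O(\log^2\lambda)}$ and a randomized procedure $\Enc$ with the following properties. It takes $\ek$, a circuit $f$ with values in $R_Q$, and $n$ fresh input pairs. It runs in time $\poly(|f|,\lambda,n)$ and outputs a pair $(a,b)$.
\begin{enumerate}
\item If the input pairs are uniform, then the output is uniform, whatever $f$ is.
\item If they are samples, then always $\|b-\ip{a,s}-f(s)\|\le B$.
\item If they are samples and $f(s)=f'(s)$, then, given $s$ and $\ek$, the outputs for $f$ and $f'$ are within $2^{-n}$ in total variation.
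\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Evaluation.} Put $\bar s=(-s,1)$. Say that $\bC$ encrypts a bit $\beta$ with error $\theta$ if all entries of $\bar s^\top(\bC-\beta\bG)$ have norm at most $\theta$. Let $\bG^{-1}(\bC)$ be the binary expansion of $\bC$. Its entries have $0/1$ coordinates, and $\bG\bG^{-1}(\bC)=\bC$. If $\bC_1,\bC_2$ encrypt two bits with error $\theta$, then $\bG-\bC_1\bG^{-1}(\bC_2)$ encrypts their NAND with error at most $((r+1)\lceil\log Q\rceil d^2+1)\theta\le\lambda^3\theta$.

When the error is below $Q/8$, the bit can be read from the last block of $\bar s^\top\bC$, in the column that belongs to the power of two in $(Q/4,Q/2)$. For fixed $\bC$, this amounts to adding known integers selected by the bits of $s$ and comparing the sum with $\poly(\lambda)$ known thresholds. It therefore has a NAND circuit of depth $O(\log\lambda)$. Evaluating that circuit on $\ek$ gives an encryption of the same bit with error $\lambda^{O(\log\lambda)}$.

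Evaluate $f$ gate by gate, refreshing in this way after each gate. All errors stay below $Q/8$, since $\log Q\ge\log^3\lambda$. Let $\bC_{\omega,i}$ encrypt the $i$th bit of the coordinate of $f(s)$ at the basis element $\omega$. Then
\[
\Eval(f)=\sum_{\omega,i}\bC_{\omega,i}\,\bG^{-1}\big((0,\dots,0,2^i\omega)^\top\big)
\]
is a pair with $\|b-\ip{a,s}-f(s)\|\le B_1$. Here $B_1=\lambda^{O(\log\lambda)}$ does not depend on $f$, and we may take it to be an integer at least $\lambda^C$.

\emph{Sanitization.} Fix a grid in $\Z_Q$ whose consecutive points are between $10dB_1$ and $20dB_1$ apart. Let $\mathrm{rd}$ round each coordinate to this grid, and put $g=\mathrm{rd}(f(s))$. Let $\Omega_g$ be the set of pairs with $\|b-\ip{a,s}-g\|\le4dB_1$. Start from $\Eval(\mathrm{rd}\circ f)\in\Omega_g$, and apply the following step $n$ times:
\[
(a,b)\ \longmapsto\ \Eval\big(s'\mapsto\mathrm{rd}(b-\ip{a,s'})\big)+(\text{a fresh input pair})+(0,u).
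\]
The coordinates of $u$ are independent uniform integers in $[-2dB_1,2dB_1]$.

The first property is immediate. With samples, the step maps $\Omega_g$ into itself, which gives the second property with $B=14dB_1$. After a step, the first component is uniform and independent of the error. The error is a fixed element of norm at most $B_1$, plus a sample error, plus $u$. So the laws reached from any two elements of $\Omega_g$ are within $2dB_1/(4dB_1+1)<1/2$. Coupling the $n$ steps gives the third property.
\end{proof}

\subsection{Diluting Biased Samples}

\begin{lemma}\label{lem:dilute}
Let $\nu$ be a distribution on a finite set whose density with respect to the uniform distribution is at most $\Gamma$. Take $u$ independent draws from $\nu$ and $M\ge1$ independent uniform draws, and list them in random order. The list is within $u\sqrt{\Gamma/M}$ of uniform in total variation.
\end{lemma}

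\begin{proof}
For $u=1$, the likelihood ratio is an average of $M+1$ independent variables with mean one and variance at most $\Gamma$. So the distance is at most $\sqrt{\Gamma/M}$. In general, replace the draws from $\nu$ by uniform draws one at a time, conditioning on the positions and values of the other draws from $\nu$.
\end{proof}

\section{Packing with Short Keys and Short Hints}

\begin{definition}[Packing]\label{def:pack}
A \emph{packing} for $k$ receivers, with key length $w$, hint length $W$ and error $\Theta$, has hidden keys $\kappa_j(s)\in\Z_Q^w$ and fixed vectors $c_j\in\Z^W$ with $\|c_j\|_1\le\Theta$. Given a hidden message $\mu\in\Z_Q^k$, it makes a fixed number of calls to $\Enc$. It returns a hidden hint $h\in\Z_Q^W$ and decoders $F_j:\Z_Q^w\to\Z_Q$, with two properties.
\begin{itemize}
\item \textbf{Correctness.} If the input pairs are samples, then $|F_j(\kappa_j)+\ip{c_j,h}-\mu_j|\le\Theta$ for all $j$.
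\item \textbf{Obliviousness.} The decoders are determined by $\ek$ and the ciphertexts. Each plaintext, and the hint, is determined by the secret, the value $\mu$, and the preceding ciphertexts of this run.
\end{itemize}
\end{definition}

In this section $m$ is a product of $D$ distinct odd primes, each at most $2\rho$.

\begin{theorem}\label{thm:pack}
For $2\le\Delta<Q$, there is a packing for $K=\Delta^D$ receivers with key length $r2^D$,
\[
\text{hint length }\ W=\prod_{i=1}^D2i\,(2\rho)^{\lceil D/i\rceil},
\qquad\text{and error }\ \Theta=DWdB\,\Delta^D(2\Delta)^{D\Delta}.
\]
Apart from the calls to $\Enc$, its running time and the number of gates that it adds to the circuit for $\mu$ are $\poly(K,W,\lambda)$.
\end{theorem}

For $L\subseteq[D]$, let $\cF_L$ be the space of polynomials over $\Z_Q$ in $(X_x)_{x\in L}$ of degree less than $\Delta$ in each variable. For each nonempty $L$, fix a factorization $m=\prod_{x\in L}m_x$ that distributes the primes as evenly as possible, so that $m_x\le(2\rho)^{\lceil D/|L|\rceil}$. Write $\phi_x=\Phi_{m_x}(X_x)$, and write $\phi^e=\prod_x\phi_x^{e_x}$ for $e\in\Z_{\ge0}^L$. Let $\bar e_x$ be the number of integers $i\ge0$ with $i\deg\phi_x+2m_x\le\Delta$, and let $\mathcal B_L=\{e:0\le e_x<\bar e_x\text{ for all }x\}$. This box may be empty. All these objects depend on $L$. The next lemma removes one variable.

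\begin{lemma}\label{lem:step}
Given a hidden $M\in\cF_L$, one call to $\Enc$ for each $e\in\mathcal B_L$ yields pairs $(a_e,b_e)$ such that
\begin{equation}\label{eq:step}
M=\sum_{e\in\mathcal B_L}\phi^e\big(\Dec_L(a_e,b_e)-\iota_L\eta_e\big)
+\sum_{x\in L}\ \sum_{0\le i<\Delta-\bar e_x\deg\phi_x}\phi_x^{\bar e_x}X_x^i\,M_{x,i}.
\end{equation}
Here the $M_{x,i}\in\cF_{L\setminus\{x\}}$ are hidden, and $\|\eta_e\|\le B$ if the input pairs are samples. For each $x$, there are fewer than $2m_x$ values of $i$.
\end{lemma}

\begin{proof}
The polynomials $\phi_x^jX_x^i$ with $j\ge0$ and $0\le i<\deg\phi_x$ are monic, and there is one of each degree. Hence every polynomial has a unique expansion $\sum_e\phi^eg_e$ whose \emph{digits} $g_e$ have degree less than $\deg\phi_x$ in each $X_x$. If the polynomial lies in $\cF_L$, then so does each term. By \eqref{eq:tensor}, $\pi_L$ is a bijection from the possible digits to $R_Q$.

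Maintain a remainder, initially $M$, and go through $e\in\mathcal B_L$ in lexicographic order. Let $g_e$ be the current digit of the remainder at $e$. Encrypt the hidden value $\pi_L(g_e)$ to get $(a_e,b_e)$, and put
\[
\eta_e=b_e-\ip{a_e,s}-\pi_L(g_e),\qquad P_e=\Dec_L(a_e,b_e)-\iota_L\eta_e.
\]
Both are hidden values. Subtract $\phi^eP_e$ from the remainder. Since $P_e$ has degree less than $2m_x$ in $X_x$, the definition of $\bar e_x$ keeps the remainder in $\cF_L$. Since $\pi_L(P_e)=\pi_L(g_e)$, the digit of $P_e$ at $0$ is $g_e$. So the subtraction clears the digit at $e$. Its other changes are at indices that dominate $e$ coordinatewise, and these come later in the order.

At the end, every nonzero term of the remainder has $e_x\ge\bar e_x$ for some $x$. Assign it to the least such $x$, factor out $\phi_x^{\bar e_x}$, and expand the quotient in powers of $X_x$. This gives \eqref{eq:step}. Finally, $\bar e_x\deg\phi_x+2m_x>\Delta$ by definition, which bounds the number of values of $i$.
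\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
Let $y_1,\dots,y_K$ be the points of $\{0,\dots,\Delta-1\}^D$. The key $\kappa_j$ consists of the vectors $(\iota_Ls)(y_j)$ for all nonempty $L\subseteq[D]$. Given $\mu$, let $M\in\cF_{[D]}$ be the polynomial with $M(y_j)=\mu_j$ for all $j$.

Apply Lemma~\ref{lem:step} to $M$, then to each $M_{x,i}$, and so on until no variables remain. A node of this recursion with $i$ variables has at most $2i(2\rho)^{\lceil D/i\rceil}$ children. So every level has at most $W$ nodes, and there are at most $DW\Delta^D$ calls to $\Enc$. Substituting the identities \eqref{eq:step} into each other gives
\begin{equation}\label{eq:all}
M=\sum_{\nu}u_\nu\big(\Dec_{L_\nu}(a_\nu,b_\nu)-\iota_{L_\nu}\eta_\nu\big)+\sum_{z}h_zU_z,
\end{equation}
where $\nu$ ranges over the calls, $z$ ranges over the leaves, and the $h_z\in\Z_Q$ are hidden.

The multipliers $u_\nu$ and $U_z$ are integer polynomials that do not depend on $\mu$ or on $s$. Each is a product of univariate polynomials in distinct variables. Each factor is monic, has degree less than $\Delta$, and has all its roots in the closed unit disk. Hence every multiplier has $\ell_1$-norm at most $2^{D\Delta}$.

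Let $h=(h_z)_z$ and $c_j=(U_z(y_j))_z$, padded with zeros if necessary. Let $F_j$ compute
\[
\sum_\nu u_\nu(y_j)\Big((\iota_{L_\nu}b_\nu)(y_j)-\ip{(\iota_{L_\nu}a_\nu)(y_j),\,(\iota_{L_\nu}s)(y_j)}\Big),
\]
reading the vectors $(\iota_Ls)(y_j)$ from its argument. Each $U_z$ and each $u_\nu\,\iota_{L_\nu}\eta_\nu$ has individual degrees less than $\Delta$, so its value at $y_j$ is at most $\Delta^{D\Delta}$ times its $\ell_1$-norm in absolute value. Thus $\|c_j\|_1\le W(2\Delta)^{D\Delta}\le\Theta$, and evaluating \eqref{eq:all} at $y_j$ gives
\[
|F_j(\kappa_j)+\ip{c_j,h}-\mu_j|\le DW\Delta^D\cdot2^{D\Delta}\cdot dB\cdot\Delta^{D\Delta}=\Theta.
\]
Every plaintext and the hint are obtained from $s$, $\mu$ and earlier ciphertexts by interpolation, polynomial multiplication and division. This proves obliviousness and the bound on the cost.
\end{proof}

For hypergraphs we need to deliver one value to each $t$-tuple of receivers.

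\begin{lemma}\label{lem:tensor}
Take a packing for $k$ receivers with hint length $W$ and error $\Theta\ge1$. Given a hidden array $\mu\in\Z_Q^{[k]^t}$, at most $t\max(k,W)^{t-1}$ runs of the packing yield a hidden $h\in\Z_Q^{W^t}$ and decoders $F_J$ such that, if the input pairs are samples,
\[
\big|F_J(\kappa_{j_1},\dots,\kappa_{j_t})+\ip{c_J,h}-\mu_J\big|\le t\Theta^t
\]
for all $J=(j_1,\dots,j_t)$. Here $c_J=c_{j_1}\otimes\dots\otimes c_{j_t}$. The combined procedure is oblivious.
\end{lemma}

\begin{proof}
Use induction on $t$, and write $J=(j,J')$. For each $J'$, pack $(\mu_{j,J'})_j$ to obtain decoders $F_j^{J'}$ and a hint $h(J')$. For each $z\in[W]$, apply the induction hypothesis to the array $(h_z(J'))_{J'}$ to obtain decoders $F^z_{J'}$ and a hint $h^z$. Put $F_J=F_j^{J'}+\sum_zc_{j,z}F^z_{J'}$ and $h=(h^z)_z$. The error is at most $\Theta+\Theta\cdot(t-1)\Theta^{t-1}\le t\Theta^t$. Obliviousness is preserved because each new message is made of earlier hints.
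\end{proof}

\section{From Packings to Planted Independent Sets}

\begin{theorem}\label{thm:reduction}
Let $n$ be large. Suppose that there is a packing for $k$ receivers, of cost $\poly(n)$, with key length $w$, hint length $W$ and error $\Theta\ge1$. Suppose also that
\begin{equation}\label{eq:conditions}
k\le Q,\qquad \max\{B,\,t\Theta^t\}\le Q/8,\qquad
\max\big\{k,\ Q^{w+r},\ Q^{W^t+2m},\ 2^{(2m)^t}\big\}\le n^{0.01}.
\end{equation}
Then there is a $\poly(n)$-time reduction that maps $\ek$ and a list of input pairs to a hypergraph, with the following guarantees.
\begin{itemize}
\item If the pairs are uniform, the output has law $\cH_0(n,\ell,1/2)$.
\item If the pairs are samples, its law is within $n^{-0.4}$ of $\cH_{\rm pl}(n,\ell,1/2,k)$ in total variation.
\end{itemize}
\end{theorem}

\subsection{The Reduction}

Take disjoint ordered blocks $V_1,\dots,V_k\subseteq[n]$, each of size $q=\lfloor n/k\rfloor$. A \emph{label} is an element of $\Z_Q^w\times\Z_Q^r$, and the \emph{true label} of block $j$ is the hidden value $(\kappa_j,(\iota s)(j))$. Put $n_0=\lceil n^{0.02}\rceil$. In every block, assign each label to $n_0$ vertices, which we call \emph{candidates}. By \eqref{eq:conditions} there is room for this. The other vertices get arbitrary labels.

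The vertices are processed in order, block by block. A vertex of $V_i$ is \emph{active} if it is a candidate with the true label and no earlier vertex of $V_i$ has \emph{succeeded}, in the sense defined below. Let $v_i^*$ be the active vertex that succeeds, or the last active vertex if none does. For an increasing tuple $J$, write $S_J=\{v_j^*:j\in J\}$. Activity, success and the vertices $v_i^*$ are hidden values, and the reduction never learns them.

Let $\mathcal I_i$ be the family of $t$-sets that take their vertices from $t$ distinct blocks among $V_1,\dots,V_{i-1}$. The \emph{row} of $v\in V_i$ is the vector in $\{0,1\}^{\mathcal I_i}$ that says which sets $I\cup\{v\}$ are hyperedges. Finally, put
\[
\mathcal E=\{Z\in\Z_Q[X]:\ \deg Z<2m,\ \|\pi(Z)\|\le B\}.
\]
A uniform element of $\mathcal E$ is $\iota\eta$ plus a uniform multiple of $\Phi_m$ of degree less than $2m$, where $\eta$ is uniform subject to $\|\eta\|\le B$.

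\begin{construction}[The Row of a Vertex $v\in V_i$]\label{cons:row}\leavevmode
\begin{enumerate}
\item Draw a uniform table $\tau\in\{0,1\}^{\mathcal I_i}$. Define the hidden array $\mu$ by $\mu_J=\lfloor Q/2\rfloor\tau(S_J)$ if $v$ is active and $J$ is an increasing tuple in $[i-1]$, and by $\mu_J=0$ otherwise. Apply Lemma~\ref{lem:tensor} to get decoders $F_J$ and a hidden hint $h$.
\item Draw a uniform guess $\hat h\in\Z_Q^{W^t}$. Let the hidden value $g$ be $0$ if $v$ is active and $\hat h=h$, and $\lfloor Q/2\rfloor$ otherwise. Encrypt $g$ to get $(a,b)$, and draw a uniform $\hat Z\in\mathcal E$. We say that $v$ \emph{succeeds} if $\hat Z=\Dec(a,b)$.
\item Call a vertex of $V_j$ with label $(\kappa,\gamma)$ \emph{open} if $(\iota b)(j)-\ip{(\iota a)(j),\gamma}=\hat Z(j)$.
\item Consider $I\in\mathcal I_i$, and let $J$ be its increasing tuple of blocks. If some vertex of $I$ is not open, the entry of the row at $I$ is a fresh random bit. Otherwise, evaluate $F_J$ on the first components of the labels of $I$, and add $\ip{c_J,\hat h}$. The entry is $\tau(I)$ if the result has absolute value less than $Q/4$, and $1-\tau(I)$ if not.
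\end{enumerate}
\end{construction}

The rows decide every $\ell$-set that meets $\ell$ distinct blocks. Every other $\ell$-set becomes a hyperedge independently with probability $1/2$. The reduction then applies a uniform permutation to $[n]$ and outputs the result.

All hidden values are wires of one circuit, to which each row adds $\poly(n)$ gates. So the reduction runs in polynomial time and uses polynomially many input pairs.

\subsection{Analysis of the Reduction}

Suppose that the input pairs are samples, and fix the secret and $\ek$. In the \emph{idealized process}, every call $\Enc(f)$ is replaced by a call on the constant circuit with value $f(s)$. By Lemma~\ref{lem:enc}, this changes the law of the output by at most $\poly(n)2^{-n}$. A row of a vertex of $V_i$ is called \emph{planted} if it is zero on all sets $S_J\in\mathcal I_i$ and uniform elsewhere.

\begin{lemma}\label{lem:row}
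In the idealized process, condition on everything that happens before $v\in V_i$ is processed.
\begin{enumerate}
\item If $v$ is inactive, then it does not succeed, and its row is uniform.
\item If $v$ is active, then it succeeds with probability at least $n^{-0.01}$. Given success, its row is planted. Given failure, its row has density at most $n^{0.01}$ with respect to the uniform distribution.
\end{enumerate}
In the second case, the joint law of the outcome and the row depends on the past only through $v_1^*,\dots,v_{i-1}^*$.
\end{lemma}

\begin{proof}
Put $Z=\Dec(a,b)$. Since $\|\pi(Z)-g\|\le B\le Q/8$, we have $Z\in\mathcal E$ if and only if $g=0$. So success implies that $v$ is active and $\hat h=h$. An active vertex succeeds with probability $Q^{-W^t}/|\mathcal E|\ge Q^{-W^t-2m}\ge n^{-0.01}$.

By obliviousness and the idealization, the ciphertexts, the decoders, the hint and the guesses depend on $\tau$ only through $\mu$. If $v$ is inactive, then $\mu=0$. Every entry of the row is then a fresh bit or is masked by its own independent bit $\tau(I)$, so the row is uniform.

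Now let $v$ be active, and condition on $\mu$, the ciphertexts and the guesses. The bits $\tau(I)$ with $I$ not of the form $S_J$ are still independent and uniform. Hence so are the corresponding entries of the row, independently of the entries at the sets $S_J$. It remains to examine the latter. The vertex $v_j^*$ has the true label, so it is open exactly when $Z(j)=\hat Z(j)$.

If $v$ succeeds, then all $v_j^*$ are open and $\hat h=h$. By Lemma~\ref{lem:tensor}, the value computed for $S_J$ in step 4 is within $Q/8$ of $\lfloor Q/2\rfloor\tau(S_J)$. The entry at $S_J$ is therefore zero.

If $v$ fails, then $Z-\hat Z$ is a nonzero polynomial of degree less than $2m$ over the field $\Z_Q$. Since $k\le Q$, fewer than $2m$ of the $v_j^*$ are open. So all but at most $(2m)^t$ entries of the row are independent uniform bits, and the density is at most $2^{(2m)^t}\le n^{0.01}$. Averaging over the conditioning preserves this bound.

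The last assertion holds because, for an active vertex, $\mu$ is determined by $\tau$ and $v_1^*,\dots,v_{i-1}^*$, and all other randomness is fresh.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
If the input pairs are uniform, then by Lemma~\ref{lem:enc} all ciphertexts are independent of the tables. So are the decoders and the guesses. Every entry of every row is a fresh bit or is masked by its own table bit, and the output is exactly $\cH_0(n,\ell,1/2)$.

Now suppose that the pairs are samples, and consider the idealized process. Since the final permutation is uniform, we may first permute each block independently and uniformly without changing the law of the output.

Condition on everything before block $i$, including the permutations of the earlier blocks. By Lemma~\ref{lem:row}, the active vertices of $V_i$ are independent identical trials, stopped at the first success. All $n_0$ trials fail with probability at most $\exp(-n^{0.01})$. Otherwise, condition on the number $u<n_0$ of failures. The block then has one planted row, $u$ rows from a common law of density at most $n^{0.01}$, and at least $q-n_0$ uniform rows, all independent. After the block is permuted, the position of $v_i^*$ is uniform. Given that position, Lemma~\ref{lem:dilute} shows that the other rows are within
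\[
n_0\sqrt{n^{0.01}/(q-n_0)}=O(n^{-0.47})
\]
of uniform.

Thus, whatever the past, block $i$ is within $O(n^{-0.47})$ of the following step: choose a uniform vertex of $V_i$, give it a planted row with respect to the previously chosen vertices, and give all other vertices uniform rows. These $k$ steps generate a random hypergraph with an independent set that has one uniform vertex in each block. After the final permutation, its law is exactly $\cH_{\rm pl}(n,\ell,1/2,k)$. The total distance, including the idealization, is $O(kn^{-0.47})+\poly(n)2^{-n}\le n^{-0.4}$.
\end{proof}

\section{Hardness from Circular Module-LWE}\label{sec:params}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\Lambda=\log\log n$, $\varepsilon=1/(100\ell)$ and $c=\varepsilon/(20C)$. All asymptotic estimates below are uniform in $D$.

\emph{The ring.} Let
\[
\rho=\big\lfloor2^{\varepsilon\Lambda/(D\log D)}\big\rfloor,\qquad N=\rho^D.
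\]
Since $D\log D\le c\Lambda/\log\Lambda$, we have $\rho\ge\Lambda^2\ge D^2$. Hence $N=(\log n)^{(1-o(1))\varepsilon/\log D}$ and $2^D=N^{o(1)}$. By the prime number theorem, $(\rho,2\rho]$ contains at least $D$ primes. Let $m$ be the product of $D$ of them, so that $N\le d\le m\le N^{1+o(1)}$.

\emph{The other parameters.} Let
\[
\Delta=\big\lfloor N^{1/(10C)}\big\rfloor,\qquad r=\big\lfloor(\log n)/\Delta^4\big\rfloor,
\]
and let $Q$ be a prime with $\Delta^2-1\le\log Q\le\Delta^2$. Then $m\le\sqrt{\log n}\le r$ and $\lambda\le\log^2n$. Also $\log\Delta=\Omega(\Lambda/\log\Lambda)$, so each of $\Lambda$, $\log\lambda$ and $2^D$ is $\Delta^{o(1)}$. Hence
\[
\log^3\lambda\le\log Q\le N^{1/(5C)}\le\lambda^{1/(2C)},
\]
and Assumption~\ref{ass:A} applies. Since $(2C+4)/(10C)\le0.4$, its security level satisfies
\begin{equation}\label{eq:security}
\log T=\frac{rd}{\log^CQ}\ge\frac{N\log n}{2\Delta^{2C+4}}\ge\sqrt N\log n.
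\end{equation}

\emph{The packing.} Theorem~\ref{thm:pack} serves $K=\Delta^D\ge(\log n)^{cD/\log D}$ receivers, and we use the first $k$. We have $\prod_{i\le D}2i\le(2D)^D\le N$ and $\sum_{i\le D}\lceil D/i\rceil\le D(2+\ln D)\le3D\log D$. Therefore
\[
W\le N^{5\log D}\le(\log n)^{5\varepsilon},\qquad \log\Theta\le\Delta^{1+o(1)},\qquad\log K\le\Lambda^2.
\]
The last two bounds give $K\le\min(Q,n^{0.01})$ and $\max\{B,t\Theta^t\}\le Q/8$. Moreover,
\[
(r2^D+r)\log Q\le\frac{2^{D+1}\log n}{\Delta^2}=o(\log n),
\]
and both $(W^t+2m)\log Q$ and $(2m)^t$ are at most $\sqrt{\log n}$. This verifies \eqref{eq:conditions}.

\emph{Conclusion.} Run the reduction of Theorem~\ref{thm:reduction}, and keep each hyperedge independently with probability $2p$. This turns both models at density $1/2$ into the same models at density $p$. Suppose that a circuit of size $n^{(\log n)^{c/\log D}}$ distinguishes them with advantage more than $n^{-1/3}$. Compose it with the reduction, and fix the random choices by averaging. By \eqref{eq:security}, the resulting circuit has size less than $T$. It distinguishes samples from uniform pairs with advantage at least $n^{-1/3}-n^{-0.4}>1/T$, contrary to Assumption~\ref{ass:A}.
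\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For the first item, take a constant $D$ with $cD/\log D\ge a$. For the second, take the largest permitted $D$ and $k$. The size bound of Theorem~\ref{thm:main} is then still superpolynomial. A certificate always outputs at least $k$ on the planted model, so it does so on the null model with probability at least $1-n^{-1/3}$.
\end{proof}

\section{Larger Independent Sets from a Key Cycle}\label{sec:cycle}

Given a matrix $\bA\in\{0,1\}^{k_0\times K}$, a \emph{sparse encryption} of $\mu\in\Z_Q^{k_0}$ is $\bA g+\eta+\mu$, where $g\in\Z_Q^K$ is a fresh uniform key and $\eta$ is an error. This is a secret-key form of packed Regev encryption \cite{PVW08}. When $\bA$ has sparse rows, its ordinary security is an instance of sparse LWE \cite{JLS24,BBTV24}.

\begin{assumption}[Key Cycle with Sparse LWE]\label{ass:B}
There are constants $C\ge2$ and $\delta>0$ such that the following holds for the parameters of Assumption~\ref{ass:A} and all $K,k_0$ with $\lambda^{1/\delta}\le K\le k_0\le Q$. There are a matrix $\bA\in\{0,1\}^{k_0\times K}$ with at most $\log^2k_0$ ones per row, and a distribution of errors with entries bounded by $K^C$, for which Assumption~\ref{ass:A} remains true when $\ek$ is extended by
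\begin{itemize}
\item a sparse encryption of $2^is_z\mathbf 1_j$, for every bit $s_z$ of $s$, every $0\le i<\lceil\log Q\rceil$ and every standard basis vector $\mathbf 1_j$; and
\item GSW encryptions under $s$ of the bits of all keys $g$ used in these sparse encryptions.
\end{itemize}
\end{assumption}

\begin{remark}
The intended matrix is random. Key cycles between GSW and packed Regev encryption with a dense matrix appear in \cite{GP21}. That assumption also allows leakage of encryption randomness, which is what the attack of \cite{HJL21} exploits. Assumption~\ref{ass:B} has no such leakage. However, we have not seen the sparse version studied, and we regard it as more speculative than Assumption~\ref{ass:A}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Hidden values may now depend on the keys $g$ as well as on $s$, since all their bits are encrypted in $\ek$. The preceding proofs are unchanged. Use the parameters of Section~\ref{sec:params} with a constant $D$ such that $c\delta D/\log D\ge2$. Then $K=\Delta^D$ satisfies $K^\delta\ge\log^2n\ge\lambda$. Put $k_0=\lfloor2^{\sqrt\Delta}\rfloor$. Then $K\le k_0\le\min(Q,n^{0.01})$, the extended evaluation key has size $\poly(n)$, and each row of $\bA$ has at most $\Delta$ ones.

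We build a packing for $k_0$ receivers. Given a hidden $\mu\in\Z_Q^{k_0}$, encrypt each $\mu_j$ to get $(a_j,b_j)$. The coordinate of $b_j-\ip{a_j,s}$ at the basis element $1$ is within $B$ of $\mu_j$. It has the form $\beta_j+\sum_z\alpha_{j,z}s_z$ with known coefficients in $\Z_Q$. Add to the vector $(\beta_j)_j$ the sparse encryptions selected by the binary digits of all the $\alpha_{j,z}$. This gives a known vector
\[
u=\mu+\bA g^*+\eta^*,\qquad \|\eta^*\|_\infty\le B+k_0\lambda\lceil\log Q\rceil^2K^C\le2^{O(\sqrt\Delta)}.
\]
Here $g^*$ is a sum of keys selected by the ciphertexts, so it is a hidden value.

Apply Theorem~\ref{thm:pack} to $-g^*$, obtaining decoders $F_i$ and a hint $h$. Give receiver $j$ all keys $\kappa_i$ with $\bA_{ji}=1$, and put
\[
F_j'=u_j+\sum_i\bA_{ji}F_i(\kappa_i),\qquad c_j'=\sum_i\bA_{ji}c_i.
\]
Then $F_j'+\ip{c_j',h}$ is within $\Delta\Theta$ of $u_j-(\bA g^*)_j=\mu_j+\eta_j^*$, and $\|c'_j\|_1\le\Delta\Theta$. The vector $u$ is determined by $\ek$ and the ciphertexts, so the procedure is oblivious.

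This packing has hint length $W$ and error at most $2^{\Delta^{1+o(1)}}$. Its key length is $w=\Delta r2^D$, and $(w+r)\log Q\le2^{D+1}(\log n)/\Delta=o(\log n)$. So \eqref{eq:conditions} holds for every $k\le k_0$, and we conclude as in the proof of Theorem~\ref{thm:main}. Since $D$ is constant, both $\log k_0$ and $\sqrt N$ are $(\log n)^{\Omega(1)}$.
\end{proof}

\end{document}
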